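\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\epsilon}
\newcommand{\KS}{\mathrm{KS}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Killip--Simon problem on an arbitrary compact set\\ of positive measure}
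\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Killip and Simon characterized the spectral measures of Hilbert--Schmidt perturbations of the free Jacobi matrix. Eichinger and Yuditskii extended their theorem to every finite system of intervals. We prove a theorem of this kind for every compact set $E\subset\R$ of positive Lebesgue measure, with no homogeneity, regularity or Widom condition. It comes with explicit spectral weights, an exact sum rule whose coefficient terms are nonnegative, and a one-to-one parametrization of the Killip--Simon class. The coefficient terms are uniformly comparable with the classical ones if and only if $E$ satisfies the Widom condition, and for some sets the description by square summable deviations is false. The proof rests on an identity for the cross-ratio of four Weyl functions.
\end{abstract}

\section{Introduction}

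\subsection{Main result}

Let $J_+$ be a bounded one-sided Jacobi matrix with coefficients $b(n)\in\R$, $n\ge0$, and $a(n)>0$, $n\ge1$. We write $\sigma$ for its spectral measure, $\sigma'$ for the density of the absolutely continuous part, and $r_+(z)=\int(x-z)^{-1}d\sigma(x)$. If the essential spectrum is contained in a compact set $E$, then $X$ denotes the set of eigenvalues outside $E$.

A two-sided Jacobi matrix $J$ consists of two one-sided matrices, on the sites $n\ge 0$ and $n\le-1$, coupled by $a(0)$. Let $r_\pm$ be their resolvent functions at the sites $0$ and $-1$, and put
\[
m_+=a(0)^2r_+,\qquad m_-=1/r_- .
\]
The \emph{isospectral set} $J(E)$ consists of all $J$ with spectrum in $E$ that are reflectionless, that is, $m_+=\overline{m_-}$ a.e.\ on $E$. It carries the topology of entrywise convergence.

\medskip\noindent
\textit{(1) Killip--Simon Theorem} \cite{KS}. The sequences $a(n)-1$ and $b(n)$ are in $\ell^2$ if and only if the essential spectrum is $E=[-2,2]$ and
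\begin{equation}\label{old}
\int_E|\log\sigma'(x)|\,\dist(x,\R\setminus E)^{1/2}dx+\sum_{x\in X}\dist(x,E)^{3/2}<\infty .
\end{equation}

\noindent
\textit{(2) Damanik--Killip--Simon Theorem} \cite{DKS}. Let $E$ be the spectrum of a periodic matrix with all gaps open. Then the same spectral conditions hold if and only if the distances from the shifts of $J_+$ to $J(E)$ are square summable.

\medskip\noindent
\textit{(3) Eichinger--Yuditskii Theorem} \cite{EY}, see \cite{Y} for the final version. Let $E$ be any system of $g+1$ disjoint nondegenerate intervals. The elements of $J(E)$ have the form $a(n)^2=\mathcal A(\alpha-\mu n)$, $b(n)=\mathcal B(\alpha-\mu n)$, where $\alpha\in\R^g/\mathbb Z^g$ and $\mathcal A,\mathcal B$ are built from theta functions. A matrix $J_+$ has essential spectrum $E$ and obeys \eqref{old} if and only if, for some sequence $\alpha_n$,
\begin{equation}\label{EY}
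\alpha_{n+1}-\alpha_n+\mu\in\ell^2,\qquad a(n)^2-\mathcal A(\alpha_n)\in\ell^2,\qquad b(n)-\mathcal B(\alpha_n)\in\ell^2 .
\end{equation}

Another coefficient condition for finitely many intervals was obtained by large deviations in \cite{GNR}. Free and periodic backgrounds of infinite multiplicity are treated in \cite{M}. For sets with infinitely many gaps there is a theory of $J(E)$ and of the Szeg\H o class, which requires $E$ to be homogeneous \cite{SY,PY} or of Parreau--Widom type \cite{C}. Here we extend (3) to \emph{all compact sets of positive Lebesgue measure}.

From now on $E=[\bb_0,\ba_0]\setminus\bigcup_{j\ge1}(\ba_j,\bb_j)$ is such a set. Let $\bc_j$ be the midpoint and $\rho_j$ the half-length of the $j$-th gap, and let $\bC=(\bc_j)$. Put
\begin{equation}\label{W}
W(z)=\sqrt{(z-\ba_0)(z-\bb_0)}\;\prod_{j\ge1}\sqrt{1-\frac{\rho_j^2}{(z-\bc_j)^2}},\qquad W(z)\sim z\ \text{ at }\infty .
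\end{equation}
Our spectral weights are
\[
w(x)=|W(x)|,\quad x\in E,\qquad\qquad F(x)=\Big|\int_{x^*}^xW(u)\,du\Big|,\quad x\in\R,
\]
where $x^*$ is a point of $E$ nearest to $x$. In particular, $F=0$ on $E$ and $F(\bc_j)=+\infty$.

\begin{definition}\label{defKS}
A matrix $J_+$ belongs to $\KS(E)$ if its essential spectrum is contained in $E$ and, possibly after a change of the single entry $b(0)$,
\begin{equation}\label{new}
\int_E|\log\sigma'(x)|\,w(x)\,dx+\sum_{x\in X}F(x)<\infty .
\end{equation}
\end{definition}

The change of $b(0)$ serves to move eigenvalues away from the points $\bc_j$. For a finite system of intervals this is exactly the class in (3). Indeed, in that case $w\asymp\dist(x,\R\setminus E)^{1/2}$, and $F\asymp\dist(x,E)^{3/2}$ near $E$. Condition \eqref{old} does not depend on $b(0)$, and only finitely many values of $b(0)$ produce an eigenvalue at some $\bc_j$.

To state the coefficient condition we need a substitute for the coordinate $\alpha$. Let $\T=\prod_j\overline\R$, where $\overline\R=\R\cup\{\infty\}$, be the product of one circle for each gap. Arithmetic operations on $\T$ are performed coordinatewise, and $r_+(\bC)$ stands for $(r_+(\bc_j))_j\in\T$.

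\begin{proposition}\label{charts}
Each of the maps $J\mapsto r_+(\bC)$ and $J\mapsto m_+(\bC)$ is a homeomorphism of $J(E)$ onto $\T$. Consequently there are continuous functions $A>0$ and $B$ on $\T$ such that
\[
a(0)^2=A(r_+(\bC)),\qquad b(-1)=B(m_+(\bC))\qquad\text{for all }J\in J(E).
\]
\end{proposition}

Arbitrary coefficients $a(n),b(n)$ and a point $t_0\in\T$ generate a \emph{trajectory}
\begin{equation}\label{traj}
s_n=b(n)-\bC-\frac1{t_n},\qquad t_{n+1}=\frac{s_n}{a(n+1)^2},\qquad n\ge0,
\end{equation}
and \emph{deviations} $\e_a(n)$, $n\ge1$, and $\e_b(n)$, $n\ge0$, defined by
\begin{equation}\label{dev}
a(n)^2=A(t_n)(1+\e_a(n)),\qquad b(n)=B(s_n)+\e_b(n).
\end{equation}
We measure the deviations by the nonnegative functions
\begin{align*}
h_b(s,b)&=\max_{u\in\R}\int_u^b\big(v-B(s+v-b)\big)\,dv,\\
h_a(t,a)&=\max_{u>0}\int_u^{a^2}\Big(1-\frac{A(a^2t/v)}v\Big)dv,
\end{align*}
and we set
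\[
\Sigma(J_+,t_0)=\sum_{n\ge0}h_b(s_n,b(n))+\sum_{n\ge1}h_a(t_n,a(n)).
\]
Both integrands turn out to be strictly increasing in $v$. Hence each term vanishes exactly when the corresponding deviation does.

\begin{theorem}\label{main}
Let $E\subset\R$ be a compact set of positive Lebesgue measure.
\begin{itemize}
\item[(i)] $J_+\in\KS(E)$ if and only if $\Sigma(J_+,t_0)<\infty$ for some $t_0\in\T$. Such a point is unique, namely $t_0=r_+(\bC)$.
\item[(ii)] Let the essential spectrum of $J_+$ be contained in $E$. Let $J^\circ\in J(E)$ be determined by $r_+^\circ(\bC)=r_+(\bC)$, and let $\sigma^\circ$ and $X^\circ$ correspond to $J^\circ_+$. Then, as an identity in $[0,\infty]$,
\begin{equation}\label{sumrule}
\frac1{2\pi}\int_E\log\frac{(\sigma^\circ)'}{\sigma'}\,w\,dx+\sum_{x\in X}F(x)
=\sum_{x\in X^\circ}F(x)+\Sigma(J_+,r_+(\bC)).
\end{equation}
\item[(iii)] The point $t_0$ and the sequences $\sgn\e_a(n)\sqrt{h_a(t_n,a(n))}$ and $\sgn\e_b(n)\sqrt{h_b(s_n,b(n))}$ define a bijection of $\KS(E)$ onto $\T\times\ell^2\times\ell^2$.
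\end{itemize}
\end{theorem}

\begin{remark}
For $E=[-2,2]$ we have $A=1$ and $B=0$. Thus $h_b=b^2/2$, $h_a=a^2-1-\log a^2$, and \eqref{sumrule} is the $P_2$ sum rule of \cite{KS}. For finitely many intervals, the theorem adds to (3) an exact identity and a unique choice of parameters. The parameters in \eqref{EY} are not unique.
\end{remark}

It is natural to ask whether $\Sigma$ can always be replaced by the classical expression
\[
\Sigma_0(J_+,t_0)=\frac12\sum_{n\ge0}\e_b(n)^2+\capa(E)^2\sum_{n\ge1}\big(\e_a(n)-\log(1+\e_a(n))\big),
\]
which is finite exactly when $\e_a,\e_b\in\ell^2$. Here $\capa$ is the logarithmic capacity. The answer is negative. Let $G$ be the Green function of $\overline\C\setminus E$ with pole at infinity, and define the Widom sum
\[
\cW=\cW(E)=\sum_{j\ge1}G_j,\qquad G_j=\sup_{(\ba_j,\bb_j)}G .
\]

\begin{theorem}\label{widom}
\begin{itemize}
\item[(i)] If $\cW<\infty$, then $e^{-4\cW}\Sigma_0\le\Sigma\le e^{4\cW}\Sigma_0$.
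\item[(ii)] If $\cW=\infty$, then there is no constant $C$ such that $\Sigma_0\le C\Sigma$ on $\KS(E)$.
\item[(iii)] There exist a compact set $E$ of positive measure and $J_+\in\KS(E)$ such that $\e_b\notin\ell^2$ for $t_0=r_+(\bC)$.
\end{itemize}
\end{theorem}

We do not know whether a matrix as in (iii) exists for every set with $\cW=\infty$.

\subsection{Basic ideas of the method and the structure of the paper}

Several ingredients come from earlier work. Combining a step-by-step sum rule with the semicontinuity of entropy is the method of \cite{KS}. Trace formulas for the transmission coefficient were applied to $\ell^2$ problems in \cite{DK}. From \cite{EY,Y} we take the ideas of marking one point in each gap, of using the values of $r_+$ there, and of completing $J_+$ by the left half of an element of $J(E)$. In those papers the marked points are the zeros of the Ahlfors function, and the problem is reduced to block Jacobi matrices whose block size grows with the number of gaps. Our argument is scalar.

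The \emph{first observation} concerns a nonnegative spectral functional $H$ of a two-sided matrix. Suppose that the right halves of two matrices have the same Weyl values on $\bC$. If we exchange these halves, the sum of the two functionals changes by a single Taylor coefficient at infinity. This holds for every $E$, because the choice of midpoints makes $W$ bounded in truncated cones over $E$.

The \emph{second observation} is that this exchange rule and the inequality $H\ge0$ are enough to compute $H$ for a matrix glued from two suitable reflectionless halves. The results are the functions $h_a$ and $h_b$. No Hardy spaces in $\overline\C\setminus E$ are involved, which is why no Widom condition appears.

Section 2 proves the exchange rule, and Section 3 proves Proposition \ref{charts}. In Section 4 we find the increment of the functional under one shift. Theorems \ref{main} and \ref{widom} are proved in Sections 5 and 6.

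\section{KS-functional}

\subsection{A formula of Jensen type}

We can rewrite \eqref{W} as
\[
W(z)=(z-\bb_0)\exp\int_{\bb_0}^{\ba_0}\frac{\xi(x)\,dx}{x-z},
\]
where $\xi=1/2$ on $E$, $\xi=0$ on $(\ba_j,\bc_j)$ and $\xi=1$ on $(\bc_j,\bb_j)$. So $W$ is a Herglotz function, that is, it maps $\C_+$ to itself. It is positive on $(\ba_j,\bc_j)$ and on $(\ba_0,\infty)$, and negative on $(\bc_j,\bb_j)$ and on $(-\infty,\bb_0)$. The numbers $\kappa_j=-\operatorname{Res}_{\bc_j}W>0$ are point masses of a finite measure, so $\sum\kappa_j<\infty$.

Almost everywhere on $E$ we have $W(x+i0)=iw(x)$ with $w(x)>0$. The boundary value agrees with the product \eqref{W}, by the $L^2$ continuity of the Hilbert transform and the monotonicity of the partial products on $E$. In particular $w$ is bounded.

Let $\Delta_j=\{x+iy\in\C_+:|x-\bc_j|+y<\rho_j\}$. Let $\Lambda_j$ be the upper boundary of this triangle, oriented from $\ba_j$ to $\bb_j$.

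\begin{lemma}\label{bounded}
For $z\in\C_+$ we have $\prod_{j:\,z\notin\Delta_j}|1-\rho_j^2(z-\bc_j)^{-2}|\le e^{45}$.
\end{lemma}

\begin{proof}
Let $z=x+iy\notin\Delta_j$, so that $\rho_j\le|x-\bc_j|+y$, and let $\zeta_j=\rho_j^2(z-\bc_j)^{-2}$. If $|x-\bc_j|\ge4y$, then $|\zeta_j|\le25/16$ and $2\cos\arg\zeta_j\ge30/17>25/16$. Hence $|1-\zeta_j|\le1$. The remaining gaps have $\rho_j\le5y$ and lie in $[x-9y,x+9y]$. For them $\sum|\zeta_j|\le y^{-2}\cdot5y\cdot9y=45$.
\end{proof}

\begin{lemma}\label{jensen}
Let $f$ be meromorphic in $\C\setminus E$ and real on $\R\setminus E$, and let $f(\C_+)\subset\C\setminus(-\infty,0]$. Denote by $Z,P\in[0,\infty]$ the sums of $F$ over the zeros and over the poles of $f$ in $\R\setminus E$, with multiplicities. Let $Z_j,P_j$ be the contributions of the $j$-th gap.
\begin{itemize}
\item[(a)] If $f(\bc_j)\ne0,\infty$ for all $j$, then $Z_j+\kappa_j\log|f(\bc_j)|=P_j+d_j$, where $\sum|d_j|<\infty$.
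\item[(b)] If $f(\bc_j)=1$ for all $j$ and $f=1+f_2z^{-2}+O(z^{-3})$ at infinity, then
\[
\frac1\pi\int_E\log|f|\,w\,dx+Z=P-f_2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $L$ be the principal logarithm of $f$ in $\C_+$. Since $|\Im L|<\pi$, we have $L/(z+i)\in H^2(\C_+)$. Therefore $\sup_{0<y<R}|L(x+iy)|$ is locally integrable for each $R$. Together with Lemma \ref{bounded}, this justifies both applications of Cauchy's theorem below: shift the contour upwards and use dominated convergence.

(a) Let $\theta_j=\Im L(\bc_j+i0)$ and
\[
d_j=\frac1\pi\Im\int_{\Lambda_j}(L-i\theta_j)W\,dz .
\]
The same two estimates give $\sum|d_j|<\infty$. Move $\Lambda_j$ down to the gap, with a small semicircle above $\bc_j$. In the limit the semicircle contributes $\kappa_j\log|f(\bc_j)|$ to $d_j$. On the gap,
\[
\frac1\pi(\Im L(x+i0)-\theta_j)W(x)=(N_0(x)-N_\infty(x))|W(x)|,
\]
where $N_0$ and $N_\infty$ count the zeros and the poles between $x$ and $\bc_j$. The left-hand side is integrable, since it vanishes near $\bc_j$. Finally, $\int N_0|W|=Z_j$ and $\int N_\infty|W|=P_j$.

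(b) Now $\theta_j=0$. Integrate $LW$ over the boundary of $\{z\in\C_+:|z|<R\}\setminus\bigcup\Delta_j$, take the imaginary part, and divide by $\pi$. The set $E$ contributes $\frac1\pi\int_E\log|f|\,w\,dx$, and $\Lambda_j$ contributes $d_j$. The two outer segments are treated as in (a), with $\infty$ in place of $\bc_j$. The contribution of the large semicircle tends to $f_2$. The total is zero.
\end{proof}

\subsection{The exchange rule}

By a \emph{pair} $(m_-,m_+)$ we mean two functions that are meromorphic in $\overline\C\setminus E$ and real on $\R\setminus E$, such that $m_+$ and $-m_-$ are Herglotz functions. We define
\begin{equation}\label{H}
H(m_-,m_+)=\frac1{2\pi}\int_E\log\frac{|m_+-m_-|^2}{4|\Im m_+\Im m_-|}\,w\,dx+\sum_{\substack{x\in\R\setminus E\\ m_+(x)=m_-(x)}}F(x),
\end{equation}
where the values in the sum are compared in $\overline\R$. The numerator exceeds the denominator by $|m_+-\overline{m_-}|^2$. Hence $H\in[0,\infty]$, and the integral vanishes only if $m_+=\overline{m_-}$ a.e.\ on $E$. The value of $H$ does not change if one M\"obius automorphism of $\C_+$ is applied to both functions.

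If a two-sided matrix $J$ has essential spectrum in $E$, its functions $m_\pm$ form a pair, and we write $H(J)=H(m_-,m_+)$. We have
\begin{equation}\label{weyl}
m_\pm=-a(0)\frac{u^\pm(0)}{u^\pm(-1)},\qquad m_+=-\frac{a(0)^2}z+O(z^{-2}),\qquad m_-=-z+b(-1)+O(z^{-1}),
\end{equation}
where $u^\pm$ solves $Ju=zu$ and is square summable at $\pm\infty$. So the sum in \eqref{H} runs over the eigenvalues of $J$ outside $E$, and it equals $\tr F(J)$. Thus $H(J)=0$ if and only if $J\in J(E)$. A shift of $J$ acts on $m_+(x)$ and $m_-(x)$ by the same real M\"obius map, so it preserves $H(J)$.

\begin{lemma}\label{exchange}
Let $(m_-,m_+)$ and $(\tilde m_-,\tilde m_+)$ be pairs. Assume that, for every $j$, the values $m_+(\bc_j)$ and $\tilde m_+(\bc_j)$ coincide and differ from both $m_-(\bc_j)$ and $\tilde m_-(\bc_j)$. Assume also that
\begin{equation}\label{f2}
\frac{(m_+-\tilde m_+)(m_--\tilde m_-)}{(\tilde m_+-m_-)(m_+-\tilde m_-)}=\frac{f_2}{z^2}+O(z^{-3}).
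\end{equation}
Then
\[
H(m_-,m_+)+H(\tilde m_-,\tilde m_+)+f_2=H(m_-,\tilde m_+)+H(\tilde m_-,m_+).
\]
\end{lemma}

\begin{proof}
The left-hand side of \eqref{f2} equals $f-1$, where
\[
f=\frac{(m_+-m_-)(\tilde m_+-\tilde m_-)}{(\tilde m_+-m_-)(m_+-\tilde m_-)} .
\]
Fix $z\in\C_+$. The map $\zeta\mapsto(\zeta-m_-(z))/(\zeta-\tilde m_-(z))$ sends $\C_+$ to a convex set not containing $0$, and $f(z)$ is a quotient of two points of this set. Hence $f(z)\notin(-\infty,0]$.

The cross-ratio $f$ is M\"obius invariant, so at a given $x\in\R\setminus E$ we may assume that all four functions are finite. This shows that $f(\bc_j)=1$. Moreover, each of the four differences then has a positive derivative at $x$. So the order of $f$ at $x$ is the number of coincidences in the numerator minus the number of coincidences in the denominator.

On $E$, the sum of the logarithms in \eqref{H} for the two given pairs equals the sum for the two exchanged pairs plus $2\log|f|$. It remains to apply Lemma \ref{jensen}(b). No infinite quantities are subtracted in this argument.
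\end{proof}

\section{Coordinates on $J(E)$}

We write $E_k\to E$ if both the Hausdorff distance between these compact sets and the measure of their symmetric difference tend to zero. We use the following fact \cite[Proposition 3.1]{PR}: if $E_k\to E$ and $J_k\in J(E_k)$, then every entrywise limit point of $J_k$ belongs to $J(E)$. In particular, such a limit has positive off-diagonal entries, and $J(E)$ is compact.

Let $E^{(k)}$ be the closed $1/k$-neighborhood of $E$. It is a finite system of nondegenerate intervals, the midpoints of its gaps are among the $\bc_j$, and $E^{(k)}\to E$.

\begin{lemma}\label{cont}
Let uniformly bounded two-sided Jacobi matrices $J_k$ converge entrywise to a Jacobi matrix $J$. Suppose that a fixed neighborhood of $x\in\R$ contains no spectrum of any $J_k$. If real numbers $x_k$ tend to $x$, then $m_\pm(x_k;J_k)\to m_\pm(x;J)$ in $\overline\R$.
\end{lemma}

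\begin{proof}
The resolvents $(J_k-x_k)^{-1}$ converge strongly to $(J-x)^{-1}$. For $l=-1,-2$, the restriction of $(J-x)^{-1}e_l$ to $n\ge-1$ equals $u^-(l)u^+$ divided by the Wronskian. At least one of these two vectors is nonzero. Now \eqref{weyl} gives the claim for $m_+$. The proof for $m_-$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{charts}]
Both maps are continuous by Lemma \ref{cont}.

Let $J,\tilde J\in J(E)$ and $m_+(\bC)=\tilde m_+(\bC)$. The points $\bc_j$ are not eigenvalues of $J$ or $\tilde J$, so Lemma \ref{exchange} applies, and $f_2=0$ by \eqref{weyl}. Hence $H(m_-,\tilde m_+)=0$, so that $\overline{\tilde m_-}=\tilde m_+=\overline{m_-}=m_+$ a.e.\ on $E$. Since $|E|>0$, we get $\tilde m_\pm=m_\pm$ and $\tilde J=J$.

If instead $r_+(\bC)=\tilde r_+(\bC)$, we use the pair $(m_-/a(0)^2,r_+)$ and its analogue for $\tilde J$. The two factors in the numerator of \eqref{f2} are now $O(z^{-2})$ and $O(z)$, so again $f_2=0$. Thus both maps are injective.

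For a system of $g+1$ intervals, $J(E)$ and $\T$ are $g$-dimensional tori. The maps are therefore onto, by invariance of domain. In general, given $t\in\T$, take the element of $J(E^{(k)})$ that has the prescribed values at the midpoints of the gaps of $E^{(k)}$. Any limit point as $k\to\infty$ lies in $J(E)$ and has coordinates $t$, by Lemma \ref{cont}. Compactness finishes the proof.
\end{proof}

Let $J(t)$ denote the element of $J(E)$ with $r_+(\bC)=t$, and $J[s]$ the element with $m_+(\bC)=s$.

If $E_k\to E$, then for large $k$ the point $\bc_j$ lies in a gap of $E_k$, and the midpoint of this gap tends to $\bc_j$. For points $t^k$ of the torus of $E_k$, we write $t^k\to t$ if the coordinate attached to this gap tends to the $j$-th coordinate of $t$, for every $j$.

\begin{lemma}\label{approx}
Let $E_k\to E$ and $t^k\to t$, and let $A_k,B_k$ correspond to $E_k$. Then $J(t^k)\to J(t)$ and $J[t^k]\to J[t]$. In particular, $A_k(t^k)\to A(t)$ and $B_k(t^k)\to B(t)$.
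\end{lemma}

\begin{proof}
Every limit point belongs to $J(E)$ and has coordinates $t$, by Lemma \ref{cont}.
\end{proof}

\section{Increment of the functional under the shift}

\subsection{Two families of reflectionless pairs}

Fix $y\in\T$ and define
\begin{align}
m^v_\pm&=m_\pm(\,\cdot\,;J[y+v])-v,& \beta(v)&=v-B(y+v),& &v\in\R,\label{famb}\\
n^v_\pm&=q(v)\,m_\pm(\,\cdot\,;J(y/v)),& \gamma(v)&=1-1/q(v),& &v>0,\label{fama}
\end{align}
where $q(v)=v/A(y/v)$. All these pairs have $H=0$, and $m_+^v(\bC)=n^v_+(\bC)=y$. By \eqref{weyl},
\begin{equation}\label{asym}
\begin{aligned}
m_+^v&=-v+O(z^{-1}),&\qquad m_-^v&=-z-\beta(v)+O(z^{-1}),\\
n_+^v&=-v/z+O(z^{-2}),& n_-^v&=-q(v)z+O(1).
\end{aligned}
\end{equation}

\begin{lemma}\label{convex}
The maps $\beta:\R\to\R$ and $q:(0,\infty)\to(0,\infty)$ are increasing homeomorphisms. If $\beta(v_0)=0$ and $\gamma(v_1)=0$, then
\[
H(m_-^{v_0},m_+^b)=h_b(y+b,b),\qquad H(n_-^{v_1},n_+^{a^2})=h_a(y/a^2,a).
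\]
\end{lemma}

\begin{proof}
Put $h(v,u)=H(m_-^v,m_+^u)$, so that $h\ge0$ and $h(v,v)=0$. Lemma \ref{exchange} and \eqref{asym} give
\begin{equation}\label{four}
h(v,u)+h(\tilde v,\tilde u)+(u-\tilde u)(\beta(v)-\beta(\tilde v))=h(v,\tilde u)+h(\tilde v,u).
\end{equation}
For $u=v$ and $\tilde u=\tilde v$ this reads
\[
(v-\tilde v)(\beta(v)-\beta(\tilde v))=h(v,\tilde v)+h(\tilde v,v).
\]
Hence $h$ is finite. For $v\ne\tilde v$ the right-hand side is positive, because $m_+^v\ne m_+^{\tilde v}$. So $\beta$ is strictly increasing. It is onto because $B$ is continuous and bounded.

Next, \eqref{four} with $\tilde v=u$ gives
\[
h(v,\tilde u)-h(v,u)\ge(\tilde u-u)(\beta(u)-\beta(v)).
\]
Interchanging $u$ and $\tilde u$ gives the matching upper bound, so $\partial_uh(v,u)=\beta(u)-\beta(v)$. Therefore $h(v_0,b)=\int_{v_0}^b\beta\,dv=h_b(y+b,b)$.

For the family \eqref{fama}, the expansions \eqref{asym} give \eqref{four} with $\gamma$ in place of $\beta$. The same argument applies, since $A$ lies between two positive constants.
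\end{proof}

In particular, a point $t_0$ and arbitrary deviations $\e_b(n)\in\R$, $\e_a(n)>-1$ determine the coefficients uniquely. Indeed, one solves in turn $\beta(b(n))=\e_b(n)$ with $y=-\bC-1/t_n$, and $q(a(n+1)^2)=1+\e_a(n+1)$ with $y=s_n$. Zero deviations give the right half of $J(t_0)$.

\subsection{The step-by-step sum rule}

Let $J_+$ have essential spectrum in $E$, and let $t_0=r_+(\bC)$. Let $J^\sharp$ be obtained from $J(t_0)$ by replacing its right half with $J_+$, keeping $a(0)$. Define
\[
Q(J_+)=H(J^\sharp).
\]
Let $J_+^{(n)}$ be $J_+$ with the first $n$ rows and columns deleted, and let $r_+^{(n)}$ be its resolvent function. The identity $a(n+1)^2r_+^{(n+1)}=b(n)-z-1/r_+^{(n)}$ shows that the trajectory \eqref{traj} is $t_n=r_+^{(n)}(\bC)$.

\begin{lemma}\label{step}
$Q(J_+)=h_b(s_0,b(0))+h_a(t_1,a(1))+Q(J_+^{(1)})$.
\end{lemma}

\begin{proof}
Write $b=b(0)$, $a=a(1)$ and $M=a^2r_+^{(1)}$. Then $M(\bC)=s_0$.

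First use \eqref{famb} with $y=s_0-b=-\bC-1/t_0$. The matrix $J[y+v_0]$ has $b(-1)=v_0$. The resolvent function of its restriction to $n\ge-1$ therefore equals $-1/(\bC+y)=t_0$ on $\bC$. So this matrix is the shift of $J(t_0)$ by one site. Cutting $J^\sharp$ between the sites $0$ and $1$, we obtain the pair $(m_-^{v_0}+b,M)$. Hence $Q(J_+)=H(m_-^{v_0},M-b)$.

Apply Lemma \ref{exchange} to $(m_-^{v_0},M-b)$ and $(m_-^b,m_+^b)$. Here $f_2=0$ by \eqref{asym}, so Lemma \ref{convex} gives
\[
Q(J_+)=h_b(s_0,b)+H(m_-^b+b,M),\qquad m_-^b+b=m_-(\,\cdot\,;J[s_0]).
\]

Now use \eqref{fama} with $y=s_0$. Since $q(v_1)=1$, the matrix $J(s_0/v_1)$ has $a(0)^2=v_1$, so it is $J[s_0]$. The last pair is therefore $(n_-^{v_1},M)$. Apply Lemma \ref{exchange} to it and $(n_-^{a^2},n_+^{a^2})$. Again $f_2=0$, and
\[
H(n_-^{v_1},M)=h_a(t_1,a)+H(n_-^{a^2},M).
\]
After division by $q(a^2)$, the pair $(n_-^{a^2},M)$ becomes the pair that defines $Q(J_+^{(1)})$.
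\end{proof}

\section{Proof of the main Theorem \ref{main}}

\subsection{From the coefficients to the functional}

\begin{lemma}\label{QS}
If $\Sigma(J_+,t_0)<\infty$, then the essential spectrum of $J_+$ lies in $E$ and $t_0=r_+(\bC)$. For every $J_+$ with essential spectrum in $E$ we have $Q(J_+)=\Sigma(J_+,r_+(\bC))$.
\end{lemma}

\begin{proof}
Iterating Lemma \ref{step} and using $Q\ge0$, we get $\Sigma(J_+,r_+(\bC))\le Q(J_+)$.

Now let $\Sigma=\Sigma(J_+,t_0)<\infty$. Let $J_+^N$ have the coefficients $b(0),a(1),\dots,b(N-1),a(N)$, followed by the right half of $J(t_N)$. Reading \eqref{traj} backwards, we see that its resolvent function equals $t_0$ on $\bC$. By Lemma \ref{step}, $Q(J^N_+)$ is a partial sum of $\Sigma$.

Attach the left half of $J(t_0)$, including $a(0)$, to $J^N_+$ and to $J_+$. This gives uniformly bounded matrices $J^N\to J$ with a common function $m_-$ and with $H(J^N)\le\Sigma$.

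The function $F\ge0$ is lower semicontinuous, and the spectral measures of each basis vector converge weakly. By Fatou's lemma,
\[
\tr F(J)\le\liminf\tr F(J^N)\le\Sigma .
\]
As $F>0$ off $E$, the essential spectrum of $J$ lies in $E$. Each $\bc_j$ has a neighborhood on which $F>\Sigma$, and no $J^N$ has spectrum there. Lemma \ref{cont} now gives $r_+(\bC)=t_0$. Thus $J=J^\sharp$.

It remains to prove that the integral in \eqref{H} is lower semicontinuous along $J^N$. For large $R$,
\[
\log(m_+^N-m_-)=\log(z+R)+\int_{-R}^R\frac{\xi_N(x)\,dx}{x-z},\qquad 0\le\xi_N\le1,
\]
and $\xi_N$ converges weakly in $L^2$ to the corresponding function for $J$. The Hilbert transform is bounded on $L^2$, so $\int_E\log|m_+^N-m_-|\,w\,dx$ converges to the corresponding integral for $J$.

The term containing $\log|\Im m_-|$ does not depend on $N$. It is finite, because on $E$ the function $2|\Im m_-|$ is the modulus of the Herglotz function $m_+(\,\cdot\,;J(t_0))-m_-$.

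Finally, $-\int_E\log\sigma'\,w\,dx$ is lower semicontinuous under weak convergence of $\sigma$. This is the semicontinuity of relative entropy \cite[Section 5]{KS}. Altogether, $Q(J_+)=H(J)\le\liminf H(J^N)\le\Sigma$.
\end{proof}

\subsection{From the functional to the spectral measure}

\begin{proof}[Proof of (ii)]
Let $(m_-,m_+^\circ)$ and $(m_-,m_+)$ be the pairs of $J^\circ$ and $J^\sharp$. As we just saw, $\log(\sigma^\circ)'$ is integrable on $E$. So is $\log^+\sigma'$, and hence the integral in \eqref{sumrule} is not $-\infty$. If some $\bc_j$ lies in $X$, it also lies in $X^\circ$, and both sides equal $+\infty$.

Otherwise put
\[
f=\frac{m_+-m_-}{m_+^\circ-m_-}.
\]
This is a quotient of Herglotz functions, with $f(\bc_j)=1$ and $f=1+O(z^{-3})$. It is the cross-ratio from Lemma \ref{exchange} with $\tilde m_-\equiv\infty$. As there, each eigenvalue of $J^\sharp$ and each point of $X^\circ$ contributes $+1$ to the order of $f$, and each point of $X$ contributes $-1$.

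On $E$ we have $m_-=\overline{m_+^\circ}$, so the logarithm in \eqref{H} equals $2\log|f|+\log((\sigma^\circ)'/\sigma')$. Lemma \ref{jensen}(b) yields \eqref{sumrule} with $Q(J_+)$ in place of $\Sigma$. Now apply Lemma \ref{QS}.
\end{proof}

\begin{proof}[Proof of (i)]
Uniqueness of $t_0$ is part of Lemma \ref{QS}. If \eqref{new} holds, then $\Sigma<\infty$ by (ii). A change of $b(0)$ can be compensated by a change of $t_0$ that preserves $s_0$, and then only one term of $\Sigma$ is affected. So every $J_+\in\KS(E)$ has $\Sigma(J_+,t_0)<\infty$ for some $t_0$.

Conversely, let $\Sigma<\infty$, so that $H(J^\sharp)<\infty$. Scale the pair of $J^\sharp$ so that $m_+=r_+$. For $\theta\in\R$ put
\[
m_{\pm,\theta}=(\theta+1/m_\pm)^{-1},\qquad f_\theta=m_{+,\theta}-m_{-,\theta}.
\]
Then $m_{+,\theta}$ is the resolvent function of $J_+$ with $b(0)$ replaced by $b(0)+\theta$, and $H(m_{-,\theta},m_{+,\theta})=H(J^\sharp)$. The functions $\log|f_\theta|$ and $\log^+|\Im m_{\pm,\theta}|$ are integrable on $E$. Hence $\log\Im m_{+,\theta}\in L^1(E,w\,dx)$, which is the first half of \eqref{new}.

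The zeros of the Herglotz function $f_\theta$ are eigenvalues of $J^\sharp$, so $Z<\infty$ in the notation of Lemma \ref{jensen}. Its poles include those of $m_{+,\theta}$. Thus it suffices to find $\theta$ with $P<\infty$.

Apart from countably many $\theta$, all values $f_\theta(\bc_j)$ are finite and nonzero. Since
\[
\int_\R\log^+|m_{\pm,\theta}(\bc_j)|\,d\theta\le2\qquad\text{and}\qquad\sum\kappa_j<\infty,
\]
we have $\sum\kappa_j\log^+|f_\theta(\bc_j)|<\infty$ for almost every $\theta$. For such $\theta$, Lemma \ref{jensen}(a) gives $\sum P_j<\infty$. On each of the two outer half-lines the zeros and poles interlace and form a bounded set, and $F$ is monotone. So these poles also give a finite sum.
\end{proof}

\begin{proof}[Proof of (iii)]
By Lemma \ref{convex}, for fixed $t_n$ the signed square root of $h_b(s_n,b(n))$ is an increasing function of $b(n)$ that maps $\R$ onto $\R$. For fixed $s_n$, the signed square root of $h_a(t_{n+1},a(n+1))$ is an increasing function of $a(n+1)$ that maps $(0,\infty)$ onto $\R$. So each element of $\T\times\ell^2\times\ell^2$ determines exactly one sequence of coefficients, and $\Sigma<\infty$ for it. These coefficients are bounded, since $h_b\to\infty$ as $|b|\to\infty$ and $h_a\to\infty$ as $a\to\infty$, uniformly on $\T$. The claim follows from (i).
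\end{proof}

\section{Proof of Theorem \ref{widom}}

\subsection{Slopes of $\beta$ and $q$}

Let first $E$ be a system of $g+1$ intervals. We recall the classical description of $J(E)$, see \cite{CSZ} or \cite[Section 5.13]{S}. The functions $m_+$ and $m_-$ are the restrictions of one meromorphic function $m$ to the upper and the lower sheet of the hyperelliptic surface of $E$. The two copies of the $j$-th closed gap form an oval $O_j$. The poles of $m$ are simple. They are $\infty_-$ and one point $p_j$ on each oval, and $J\mapsto(p_j)$ is a homeomorphism of $J(E)$ onto $\prod O_j$. The function $m$ maps $O_j$ bijectively onto $\overline\R$, and it increases when the upper gap is traversed from left to right.

For a point of $O_j$ lying over $x$, put $\hat G=G(x)$ on the upper sheet and $\hat G=-G(x)$ on the lower one. Let $\bc_j^+$ be the upper point over $\bc_j$.

Take $u\ne v$. Let $\varphi$ be the difference $m^v-m^u$ in \eqref{famb}, or $n^v-n^u$ in \eqref{fama}, and let $p_j^v,p_j^u$ be the poles of the two functions. Consider the part of the divisor $(\varphi)+\sum(p_j^v+p_j^u)$ lying over finite points. It is effective, and it has degree $2g$ by \eqref{asym}. It contains every $\bc_j^+$, also when the common value at $\bc_j^+$ is $\infty$. Its degree on each oval is even, because $\varphi$ is real there and changes sign an even number of times. Consequently this divisor equals $\sum(\bc_j^++z_j)$ with $z_j\in O_j$.

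On $E$ the two branches $\varphi_\pm$ are complex conjugate, so $\log|\varphi_+/\varphi_-|$ vanishes on $E$. It is therefore the combination of Green functions prescribed by the zeros and poles. Evaluating it at infinity with the help of \eqref{asym}, we get
\begin{equation}\label{slope}
\frac{u-v}{\beta(u)-\beta(v)}=e^{T}\qquad\text{and}\qquad\frac{u-v}{q(u)-q(v)}=\capa(E)^2e^{T},
\end{equation}
respectively, where in each case
\begin{equation}\label{T}
T=\sum_{j=1}^g\big(\hat G(p_j^v)+\hat G(p_j^u)-G(\bc_j)-\hat G(z_j)\big).
\end{equation}

\begin{proof}[Proof of (i)]
For a system of intervals, $|T|\le4\cW$. For general $E$, the Green functions of $E^{(k)}$ increase to $G$ off $E$. Thus $\cW(E^{(k)})\le\cW(E)$ and $\capa(E^{(k)})\to\capa(E)$. By Lemma \ref{approx}, the relations \eqref{slope} hold for $E$ with some $|T|\le4\cW$. It remains to change variables in
\[
h_b=\int_{v_0}^b\beta\,dv,\qquad h_a=\int_{v_1}^{a^2}(1-1/q)\,dv,
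\]
using $\beta(b)=\e_b$ and $q(a^2)=1+\e_a$.
\end{proof}

\subsection{Necessity of the Widom condition}

\begin{proof}[Proof of (ii)]
\emph{Step 1: a choice of $y$ that makes all terms of \eqref{T} nonpositive.} Consider a system of intervals and fix $\delta>0$. Cut $O_j$ at $\bc_j^+$ to obtain a closed segment, and let $p_j(s)$ be the pole of $J[s]$ on $O_j$.

The equality $p_j(s)=\bc_j^+$ holds exactly when the $j$-th coordinate of $s$ is $\infty$. If the pole is an upper point $x$ close to $\bc_j$, then $m_+(\bc_j)=\tau/(x-\bc_j)+O(1)$ with $\tau>0$, uniformly on $J(E)$. Hence $p_j$ is a continuous map of the cube $[-\infty,\infty]^g$ to the segment, and it sends the two $j$-th faces to the two endpoints.

Since $G$ is strictly concave in the gap, $\hat G$ has one maximum and one minimum on $O_j$ and is strictly monotone between them. On the segment define
\[
\psi_j=\pm\big(\min\{\hat G,G(\bc_j)\}+G_j\big),
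\]
with opposite signs on the two sides of the minimum point. This function is continuous. By the Poincar\'e--Miranda theorem there is $y\in\R^g$ such that
\[
\psi_j(p_j(y))+\psi_j(p_j(y+\delta))=0,\qquad j=1,\dots,g.
\]
On at least one side of the minimum point, $\hat G<G(\bc_j)$ except at the endpoint. It follows that
\[
\hat G(p_j(y))=\hat G(p_j(y+\delta))=:\lambda_j<G(\bc_j),
\]
and that the open arc of the segment between the two poles is $\{\hat G<\lambda_j\}$.

Along the segment, each of $m^0$ and $m^\delta$ increases from $y_j$ to $+\infty$, and then from $-\infty$ to $y_j$. Between the two poles, one function is larger than $y_j$ and the other is smaller. So $z_j$ is not on this arc, that is, $\hat G(z_j)\ge\lambda_j$. For $v=0$ and $u=\delta$, the $j$-th term of \eqref{T} is therefore at most
\begin{equation}\label{term}
\lambda_j-G(\bc_j)\le\min\{0,\lambda_j\}.
\end{equation}

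\emph{Step 2: uniformity in the approximation.} Now let $\cW(E)=\infty$ and fix $K$. For $j\le K$ choose two points $x_j'\neq x_j''$ of the $j$-th gap of $E$ at which $G>G_j/2$. For large $k$, the Green function of $E^{(k)}$ also exceeds $G_j/2$ there. Apply Step 1 to $E^{(k)}$. We claim that, for some $\delta>0$ and all large $k$,
\[
\lambda_j\le-G_j/2,\qquad j\le K .
\]

Otherwise this fails for one $j$ along sequences $\delta\to0$, $k\to\infty$. The lower points over $x_j'$ and $x_j''$ then lie between $p_j(y)$ and $p_j(y+\delta)$. So they equal $p_j(y+v')$ and $p_j(y+v'')$ for some $v',v''\in[0,\delta]$. By Lemma \ref{approx}, along a subsequence $J[y+v']$ and $J[y+v'']$ converge to the same $J\in J(E)$. By Lemma \ref{cont}, its function $m_-$ has poles at both $x_j'$ and $x_j''$. Then
\[
\langle(J-x)^{-1}e_{-1},e_{-1}\rangle=\frac1{m_-(x)-m_+(x)}
\]
vanishes twice in a gap, where it is strictly increasing. This contradiction proves the claim.

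\emph{Step 3: conclusion.} By \eqref{slope}, \eqref{term} and Lemma \ref{approx}, a limit point $y\in\T$ as $k\to\infty$ satisfies
\[
\delta\le\e\exp\Big(-\frac12\sum_{j\le K}G_j\Big),\qquad\text{where }\ \e=\delta+B(y)-B(y+\delta).
\]
Define $t_0$ by $-\bC-1/t_0=y-B(y)$. Let $b(0)=B(y)+\delta$, so that $\e_b(0)=\e$, and let all other deviations vanish. Then $\Sigma_0=\e^2/2$. On the other hand $\Sigma\le\delta\e$, since $\Sigma$ is the integral, over an interval of length $\delta$, of a function increasing from $0$ to $\e$. As $K$ is arbitrary, $\Sigma/\Sigma_0$ can be made arbitrarily small.
\end{proof}

\subsection{Deviations that are not square summable}

For a system of intervals, the shift on $J(E)$ is conjugate to the translation of $\R^g/\mathbb Z^g$ by the harmonic measures of $g$ of the intervals \cite{CSZ}. These measures depend smoothly on the endpoints, with differential of rank $g$ \cite[Section 5.6]{S}. Hence the shift is minimal for a dense set of endpoints.

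\begin{proof}[Proof of (iii)]
For every set we use the point $t_0$ with all coordinates zero, and we put $\e_a\equiv0$. We construct $\e_b$ in consecutive finite blocks, together with systems of intervals $[-2,2]=E_0\supset E_1\supset\cdots$. By Lemmas \ref{approx} and \ref{convex}, for fixed deviations each term $h_b(s_n,b(n))$ depends continuously on the set.

\emph{The set $E_k$.} Remove a short open interval $I$ from the interior of $E_{k-1}$. Put back $M$ disjoint small closed intervals inside the middle third of $I$. As they shrink to points, the Green function tends, away from these points, to the Green function of $E_{k-1}\setminus I$. The latter has a positive lower bound on the middle third. So, taking $M$ large and the intervals short, we can make the Widom sum as large as we wish.

After a small inward move of the endpoints we obtain $E_k\subset E_{k-1}$, arbitrarily close to $E_{k-1}$, such that $\cW(E_k)>k+1$ and the shift on $J(E_k)$ is minimal.

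\emph{The $k$-th block.} Consider the element of $J(E_k)$ whose poles $p_j$ are the minimum points of $\hat G$. By \eqref{T}, there are a neighborhood $U$ of its coordinate $m_+(\bC)$ and a number $\delta_0\in(0,1)$ such that
\[
T\le-\cW(E_k)+1<-k\qquad\text{for }y\in U,\ v=0,\ 0<u\le\delta_0 .
\]
Follow the trajectory for $E_k$ through the blocks already constructed. After that, put $\e_b(n)=\delta_0$ if the choice $\e_b(n)=0$ would give $s_n\in U$, and put $\e_b(n)=0$ otherwise.

In the first case, \eqref{slope} shows that $b(n)$ exceeds its zero-deviation value by at most $e^{-k}\delta_0$. Hence $h_b\le e^{-k}\delta_0^2$. By minimality, the first case keeps recurring. End the block as soon as the sum of $\e_b(n)^2$ over it reaches $1$. The sum of the terms $h_b$ over this block is then at most $2e^{-k}$.

\emph{The limit.} Choose each set so close to the preceding one that $E=\bigcap E_k$ has positive measure and that, for every $k$, the sum of the terms $h_b$ over the $k$-th block, computed for $E$, is at most $3e^{-k}$. This is possible by the continuity noted above. For this set $\Sigma<\infty$, so the resulting matrix belongs to $\KS(E)$ and $t_0=r_+(\bC)$, by Theorem \ref{main}. At the same time $\sum\e_b(n)^2=\infty$.
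\end{proof}

\end{document}
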